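# The fractional normal derivative on rough boundaries and the Jerison–Kenig theorem for $(-\Delta)^s$

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that a positive $s$-harmonic function vanishing outside a Lipschitz domain has a finite, strictly positive fractional normal derivative at almost every boundary point. This derivative satisfies a reverse Hölder inequality with exponent larger than 2. Among corkscrew open sets with Ahlfors regular boundary, the quantitative form of this Hopf lemma holds exactly when the complement also has corkscrews. We also determine the exact set of Sobolev exponents for which the Dirichlet problem is well posed on every Lipschitz domain. Finally, we prove the endpoint Besov estimate for $1<p\le 2+\varepsilon$ and the Pohozaev identity on Lipschitz domains.

## 1. Introduction

Let $n\ge2$, $0<s<1$ and $L=(-\Delta)^s$. For a bounded open set $\Omega\subset\mathbb R^n$, consider
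$$Lu=f\ \text{ in }\Omega,\qquad u=0\ \text{ outside }\Omega .$$
We write $u=Gf$ for the solution and $G(x,y)$ for the Green function. Put $\delta=\operatorname{dist}(\cdot,\partial\Omega)$, $\sigma=\mathcal H^{n-1}|_{\partial\Omega}$ and $\Delta(\xi,r)=B(\xi,r)\cap\partial\Omega$.

### 1.1 Previous results

On smooth domains, $u/\delta^s$ extends continuously to the boundary when $f$ is bounded [RS1]. Its boundary value plays the role of the normal derivative, for example in the Pohozaev identity [RS2]. There is a complete $L^p$ Sobolev theory [Gr], much of which extends to $C^{1+\tau}$ domains with $\tau>2s$ [AG].

On Lipschitz domains, the best known results are these.

* Bogdan [Bo] proved the boundary Harnack principle, and Jakubowski [Ja] obtained two-sided bounds for $G$.
* Borthagaray and Nochetto [BN] proved that $G$ maps $B^{1/2-s}_{2,1}$ to $B^{s+1/2}_{2,\infty}$ for $s>1/2$. With Li [BLN] they extended this to all $s$.
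* Colombo, Fernández-Real and Ros-Oton [CFR] proved uniform $L^2$ estimates for $G(\cdot,x_0)/\delta^s$ on the parallel surfaces $\{\delta=t\}$. They deduced a Dahlberg theorem for harmonic measure on the solid exterior. Their results also cover anisotropic stable operators.
* Ma and Yang [MY] proved $L^q\to W^{t,p}$ estimates for $s\le t<\min\{2s,s+1/2\}$. They showed that their range of $p$ is optimal, using Cantor sets and sectors.

These results do not give boundary values of $u/\delta^s$. Square estimates on parallel surfaces allow $(u/\delta^s)^2$ to concentrate on a null set, with $u/\delta^s\to0$ almost everywhere. For $s=1$ this is excluded because the normal derivative of the Green function is the density of harmonic measure [Da]. For $s<1$ that identity is lost.

### 1.2 New results

Let $L^1_s=L^1((1+|x|)^{-n-2s}dx)$, and let $B$ be a ball meeting $\partial\Omega$. We call $u$ **admissible in $B$** if:

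* $0\le u\in L^1_s$ and $u$ is continuous in $B$;
* $Lu=0$ and $u>0$ in $B\cap\Omega$;
* $u=0$ in $B\setminus\Omega$.

For $\xi\in\partial\Omega$ put
$$k(\xi,r)=r^{-s}\sup_{B(\xi,r)\cap\Omega}u .$$
We say that $u$ has **fractional normal derivative** $\partial_\nu^su(\xi)=c$ if, for some unit vector $\nu$,
$$u(x)=c\,\big((x-\xi)\cdot\nu\big)_+^s+o(|x-\xi|^s)\qquad(x\to\xi).$$
On a Lipschitz domain, $\nu$ will be the inner normal, and then $c$ is the nontangential limit of $u/\delta^s$.

**Theorem A (Hopf lemma almost everywhere).** *Let $\Omega$ be a bounded Lipschitz domain. There are $p_0>2$ and $C$, depending only on $n$, $s$ and the Lipschitz constant, such that the following holds for $\xi\in\partial\Omega$ and $R<R_0(\Omega)$. If $u$ is admissible in $B(\xi,CR)$, then $\partial_\nu^su$ exists and lies in $(0,\infty)$ almost everywhere on $\Delta=\Delta(\xi,R)$. Moreover,*
$$\operatorname{avg}_\Delta\ \sup_{r\le R}k(\cdot,r)^{p_0}\le C\,k(\xi,R)^{p_0},\tag{1.1}$$
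$$\operatorname{avg}_\Delta\ \sup_{r\le R}\Big|\log\frac{k(\cdot,r)}{k(\xi,R)}\Big|\le C.\tag{1.2}$$

In particular, $\partial^s_\nu u$ satisfies a reverse Hölder inequality with exponent $p_0$, and its logarithm is locally in BMO.

We can also say exactly how far (1.2) extends. The boundary is *Ahlfors regular* if $\sigma(\Delta(\xi,r))\simeq r^{n-1}$ for $\xi\in\partial\Omega$ and $r<\operatorname{diam}\Omega$. The set $\Omega$ has *interior corkscrews* if each such $B(\xi,r)$ contains a ball of radius $cr$ lying in $\Omega$. *Exterior corkscrews* are defined in the same way with $\mathbb R^n\setminus\overline\Omega$.

**Theorem B (geometric characterization).** *Let $\Omega$ be a bounded open set with Ahlfors regular boundary and interior corkscrews. Let $u=G(\cdot,x_0)$ with $x_0\in\Omega$. The following are equivalent.*

1. *$\Omega$ has exterior corkscrews.*
2. *Estimate (1.2) holds uniformly for all $\xi\in\partial\Omega$ and all small $R$.*

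*In that case $\partial_\nu^su$ exists and lies in $(0,\infty)$ almost everywhere.*

This is a fractional David–Jerison theorem [DJ] together with its converse. The geometry differs from the local case [AHMMT], where quantitative connectivity is necessary and exterior corkscrews are not.

Let $H^{\alpha,p}(\Omega)$ be the space of restrictions to $\Omega$ of the Bessel potential space $H^{\alpha,p}(\mathbb R^n)$. Let $\widetilde H^{\alpha,p}(\Omega)$ consist of the elements of $H^{\alpha,p}(\mathbb R^n)$ supported in $\overline\Omega$. Put $\kappa=\min\{2s,n-1\}$.

**Theorem C (fractional Jerison–Kenig theorem).** *Let $1<p<\infty$ and $\alpha\in\mathbb R$. The map*
$$L:\widetilde H^{\alpha,p}(\Omega)\to H^{\alpha-2s,p}(\Omega)$$
*is an isomorphism for every bounded Lipschitz domain $\Omega\subset\mathbb R^n$ if and only if*
$$\Big|\alpha-s-\Big(\frac1p-\frac12\Big)\Big|<\frac12
\quad\text{and}\quad
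\Big|\alpha-s-(1+\kappa)\Big(\frac1p-\frac12\Big)\Big|\le\frac12.\tag{1.3}$$

Setting $s=1$ in (1.3) gives the range of [JK]. Taking $\alpha=2s$ shows that $\|u\|_{H^{2s,p}(\mathbb R^n)}\lesssim\|f\|_{L^p(\Omega)}$ holds on all Lipschitz domains exactly when $p<1/s$ and $p\le1+1/(2s)$. The thresholds of [MY] lie on one edge of the hexagon (1.3). Theorem C gives the full gain of $2s$ derivatives on the whole hexagon.

**Theorem D (endpoint estimate and Pohozaev identity).** *Let $\Omega$ be a bounded Lipschitz domain, let $1<p\le p_0$, and let $u=Gf$. Then*
$$\|u\|_{B^{s+1/p}_{p,\infty}(\mathbb R^n)}+\|\partial_\nu^su\|_{L^p(\partial\Omega)}\le C\|f\|_{B^{1/p-s}_{p,1}(\Omega)}.\tag{1.4}$$
*Here $\partial_\nu^su$ is the almost everywhere nontangential limit of the averages of $u/\delta^s$ over Whitney cubes. For $f\in B^{1/2-s}_{2,1}(\Omega)$, with $\nu$ the inner normal,*
$$2\langle f,x\cdot\nabla u\rangle+(n-2s)\langle f,u\rangle=\Gamma(1+s)^2\int_{\partial\Omega}(\partial_\nu^su)^2\,x\cdot\nu\,d\sigma.\tag{1.5}$$

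### 1.3 Method

The main new estimate is Proposition 4.1: the mean of $\log k(\cdot,r)$ stays bounded below as $r\to0$. It replaces the missing identity with harmonic measure.

Its proof uses the Caffarelli–Silvestre extension [CS] and three devices from the local theory. These are a change of variables that is almost isometric on normal planes, as in [DFM]; the logarithm of a solution divided by a model solution, as in [FLM]; and an integration by parts from [KP]. For $s<1$, an additional error term appears that is linear in the oscillation of the boundary. We choose the test function so that a Rellich identity removes it.

## 2. Preliminaries

"Harmonic" always refers to $L$. Let $K(x)=c_{n,s}|x|^{-n-2s}$ be the kernel of $L$, let $\mathcal E$ be its energy form, and let $\mathcal I=L^{-1}$ be the Riesz potential. For $v\ge0$ put
$$m_v(x,r)=r^{2s}\int\frac{v(y)\,dy}{(r+|x-y|)^{n+2s}} .$$
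This changes by a bounded factor if $r$ changes by a bounded factor or $x$ moves by $O(r)$.

We use three known facts. The first two follow from the Poisson formula for balls [La]. The third is from [Bo]; see also [CFR, §2].

**(P1)** Let $v\ge0$ on $\mathbb R^n$. If $v$ is subharmonic in $B(x,2r)$, then $v\lesssim m_v(x,r)$ in $B(x,r)$. If it is superharmonic there, then $v\gtrsim m_v(x,r)$ in $B(x,r)$.

**(P2)** If $Lv=h$ in $B(x,2r)$, then
$$\sum_{j\le2}r^j|\nabla^jv(x)|\lesssim m_{|v|}(x,r)+r^{2s}\sum_{j\le2}r^j\sup_{B(x,2r)}|\nabla^jh|.$$

**(P3)** Let $u,v$ be admissible in $B(\xi,2r)$ for a Lipschitz epigraph, with $\xi$ on the boundary. On the part of $B(\xi,r)$ in the domain, the ratio $u\,m_v(\xi,r)/(v\,m_u(\xi,r))$ is comparable to 1 and satisfies a scale-invariant Hölder estimate. Also $u\lesssim(\delta/r)^{\beta_0}m_u(\xi,r)$ there, for some $\beta_0\in(0,s)$. The constants depend only on $n$, $s$ and the Lipschitz constant.

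Letting $r\to\infty$ in (P3) gives a Liouville theorem. A function admissible in every ball for $\{x\cdot\nu>0\}$ is a multiple of $(x\cdot\nu)_+^s$.

An admissible $u$ satisfies the sub-mean value inequality at every point of $B$. Hence $\omega:=-Lu$ is a nonnegative measure in $B$, carried by $B\setminus\Omega$. Suppose that $\Omega$ has interior corkscrews and that a large multiple of $B(\xi,r)$ lies in $B$. Then (P1), and testing with a bump function, give
$$r^sk(\xi,r)\simeq m_u(\xi,r)\simeq u(A),\qquad \omega(B(\xi,r))\lesssim r^{n-s}k(\xi,r),\tag{2.1}$$
for any $A\in\Omega$ with $\delta(A)\simeq|A-\xi|\simeq r$. The same holds for a Green function away from its pole, with $\omega$ the harmonic measure, even without boundary continuity.

For admissible $u$ and $\chi\in C_c^\infty(B)$, we have $\chi u\in H^s(\mathbb R^n)$ and
$$\mathcal E(\chi u,\chi u)=\frac12\iint u(x)u(y)(\chi(x)-\chi(y))^2K(x-y)\,dx\,dy.\tag{2.2}$$
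Indeed, a mollification $u_\varepsilon$ satisfies this identity with the extra term $\int\chi^2u_\varepsilon Lu_\varepsilon$. That term tends to $-\int\chi^2u\,d\omega=0$.

**Conventions for Sections 3–5.** Let $D=\{x_n>\phi(x')\}$ with $\operatorname{Lip}\phi\le M$, and let $u$ be admissible for $D$ in $B$. For $y\in\mathbb R^{n-1}$, write $\hat y=(y,\phi(y))$ and $k(y,r)=k(\hat y,r)$. Balls in $\mathbb R^{n-1}$ are denoted $B'(y,r)$. We only consider pairs $(y,r)$ with $B(\hat y,C_0r)\subset B$, where $C_0$ is large and may be increased finitely many times. All constants depend only on $n,s,M$.

## 3. The Rellich measure

Fix a unit vector $e$ with $e\cdot e_n>M|e'|$, so that $\overline D+\tau e\subset D$ for $\tau>0$. As in [Sa, BN], we use translations in such directions. Put
$$u^\tau=u(\cdot+\tau e),\qquad \mu_\tau=\tau^{-1}u^\tau\omega .$$

**Lemma 3.1.** *As $\tau\to0$, the measures $\mu_\tau$ converge weakly in $B$ to a measure $\mu=\mu[u,e]$ carried by $\partial D$. Moreover:*

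*(a) $\mu_\tau(B(\hat y,R))\lesssim R^{n-1}k(y,R)^2$ for $\tau\le R$, and the same bound holds for $\mu$.*

*(b) Suppose $u_j$ and $u$ are admissible in $B$ for possibly different $M$-Lipschitz epigraphs. If $u_j\to u$ locally uniformly in $B$ and in $L^1_s$, then $\mu[u_j,e]\to\mu[u,e]$ weakly.*

*(c) If $u\in H^s(\mathbb R^n)$, then $\int\zeta\,d\mu=\langle[L,\zeta]u,\partial_eu\rangle$ for $\zeta\in C_c^\infty(B)$.*

*(d) If $u=(x\cdot\nu)_+^s$, then $\mu=\Gamma(1+s)^2(e\cdot\nu)\,\mathcal H^{n-1}|_{\nu^\perp}$.*

*Proof.* Fix $\zeta\in C_c^\infty(B)$, and take $\chi\in C_c^\infty(B)$ equal to 1 near $\operatorname{supp}\zeta$. Define
$$b(v,w)=\langle Lw,\zeta v\rangle-\langle Lv,\zeta w\rangle,\qquad \|v\|_*=\|\chi v\|_{H^s}+\|v\|_{L^1_s},$$
and $D_\tau w=(w^\tau-w)/\tau$. For small $\tau$, the function $u^\tau$ is harmonic near the support of $\zeta u$. Since $b(u,u)=0$,
$$\int\zeta\,d\mu_\tau=\tau^{-1}b(u,u^\tau)=b(u,D_\tau u).$$

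We claim that $b(v,D_\tau w)$ converges as $\tau\to0$ and is bounded by $C\|v\|_*\|w\|_*$. The elementary inequality
$$\big||\xi|^{2s}-|\eta|^{2s}\big|\lesssim(1+|\xi-\eta|)^2(1+|\eta|)^{2s-1}$$
shows, by Fourier transform, that $[L,\zeta]:H^s\to H^{1-s}$ is bounded. Also $D_\tau(\chi w)\to\partial_e(\chi w)$ in $H^{s-1}$, with norm at most $C\|\chi w\|_{H^s}$. This handles
$$b(\chi v,D_\tau(\chi w))=\langle[L,\zeta](\chi v),D_\tau(\chi w)\rangle .$$
The remaining terms contain $L((1-\chi)v)$ or $L((1-\chi)w)$. These functions are smooth near $\operatorname{supp}\zeta$, with derivatives bounded by the $L^1_s$ norms, and $D_\tau$ can be moved onto the smooth factor. This proves the claim.

The convergence of $\mu_\tau$ and (c) follow. The limit is carried by $\partial D$ because $\mu_\tau$ is supported within distance $\tau$ of it.

For (a), scale to $R=1$. Then $\|u\|_*\lesssim k(y,1)$ by (2.1) and (2.2).

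In (b), identity (2.2) gives $\|\chi u_j\|_{H^s}\to\|\chi u\|_{H^s}$. Hence $\|u_j-u\|_*\to0$, and the claim applies.

In (d), put $t=x\cdot\nu$. By homogeneity, $\omega$ has no mass on $\{t=0\}$. For $t<0$ its density is
$$c_{1,s}\int_0^\infty\frac{\rho^s\,d\rho}{(\rho+|t|)^{1+2s}}=\frac{\Gamma(1+s)}{\Gamma(1-s)}|t|^{-s}.$$
Now use $\int_0^h(h-t)^st^{-s}dt=h\,\Gamma(1+s)\Gamma(1-s)$ with $h=\tau\,e\cdot\nu$. ∎

This gives a short proof of the square estimate of [CFR]:
$$\operatorname{avg}_{B'(y_0,R)}k(\cdot,r)^2\lesssim k(y_0,R)^2\qquad(0<r\le R).\tag{3.1}$$
Take $e=e_n$, $\tau=r$ and $x=\hat y-te_n$ with $r/4<t<r/2$. By (2.1), $u^r(x)\simeq r^sk(y,r)$. The density of $\omega$ at $x$ is $\int u(z)K(x-z)\,dz\gtrsim r^{-s}k(y,r)$. Integrating in $t$ and $y$ and applying Lemma 3.1(a) gives (3.1).

## 4. The logarithmic estimate

**Proposition 4.1.** *For $0<\varepsilon\le R$,*
$$\operatorname{avg}_{B'(y_0,R)}\Big|\log\frac{k(\cdot,\varepsilon)}{k(y_0,R)}\Big|\le C.\tag{4.1}$$

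*Proof.* Normalize so that $y_0=0$, $R=1$ and $k(0,1)=1$. Put $a=1-2s$. The extension
$$U(x,z)=c\int\frac{z^{2s}u(\bar x)\,d\bar x}{(|x-\bar x|^2+z^2)^{(n+2s)/2}}$$
solves $\operatorname{div}(z^a\nabla U)=0$ for $z>0$. It satisfies $z^a\partial_zU\to0$ as $z\to0$ wherever $u$ is harmonic [CS]. Below, $\nabla$ without a subscript is the gradient in $X=(x,z)$.

**Step 1. Coordinates.** Let $\psi$ be a radial mollifier supported in the unit ball of $\mathbb R^{n-1}$. Put $N=8(M+1)$ and
$$\phi_r=\frac1N\int_0^N\phi*\psi_{re^{-\tau}}\,d\tau .$$
Then $r\partial_r\phi_r=N^{-1}(\phi*\psi_r-\phi*\psi_{re^{-N}})$, so
$$|\partial_r\phi_r|\le\tfrac14,\qquad r|\partial_r\nabla_y\phi_r|\le\tfrac14.\tag{4.2}$$
Define
$$E(y,r)=|\partial_r\phi_r|+r|\nabla^2_{y,r}\phi_r|+r^2|\nabla^3_{y,r}\phi_r|.$$
Each scaled derivative here is the convolution of $\nabla_y\phi$ with the $r$-dilate of a fixed $C_c^\infty$ kernel. The kernel has mean zero, because the expression vanishes for affine $\phi$. By Plancherel's theorem,
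$$E\le C,\qquad \int_0^2\!\!\int_{B'(0,2)}E^2\,\frac{dy\,dr}{r}\le C.\tag{4.3}$$

For $t\in\mathbb R$ and $z\ge0$, write $t=r\cos\theta$ and $z=r\sin\theta$. Set
$$\lambda=\sqrt{1+|\nabla_y\phi_r|^2},\qquad F(y,t,z)=\phi_r(y)+t\,\lambda(y,r).$$
The function $F$ is Lipschitz, and $\partial_tF\ge1/2$ by (4.2). So $(y,t,z)\mapsto X=(y,F,z)$ is a bi-Lipschitz map of the closed upper half-space onto itself. It is smooth where $r>0$, and it takes $\{t>0,\ z=0\}$ onto $D\times\{0\}$.

We regard $y,t,r,\theta$ as functions of $X$. Put $J=\partial_{x_n}t=1/\partial_tF\simeq1$ and $\mathbf b=-\nabla_y\phi_r/\lambda$. We have
$$\nabla_yF=\nabla_y\phi_r+O(E),\qquad \partial_tF=\lambda+O(E),\qquad \partial_zF=O(E),$$
and the second derivatives of $F$ are $O(E/r)$. Therefore
$$\nabla t=(\mathbf b,1/\lambda,0)+O(E),\qquad r|\nabla J|+r|\nabla_{y,r}\mathbf b|\lesssim E.\tag{4.4}$$
Note that $(\mathbf b,1/\lambda,0)$ is a unit vector.

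**Step 2. The logarithm.** Let
$$H=(r+t)^s,\qquad w=\log(U/H).$$
We claim that, for $|y|\le2$ and $0<r\le2$,
$$w=\log k(y,r)+O(1),\qquad r|\nabla w|\le C.\tag{4.5}$$
Write $m=m_u(\hat y,r)$.

Suppose first that $t\le r/2$. Then $(|x-\bar x|^2+z^2)^{1/2}\simeq r+|\bar x-\hat y|$ for $\bar x$ in the support of $u$. Hence $W=z^{-2s}U$ satisfies $W\simeq r^{-2s}m$ and $r|\nabla W|\lesssim W$. Since $H=z^{2s}(r-t)^{-s}$, we have $w=\log W+s\log(r-t)$. This gives (4.5).

Suppose next that $t>r/2$. By (4.2), $x_n-\phi(y)\ge r/4$, so $u$ is harmonic in a ball $B(x,cr)$. Split $u$ with a cutoff in that ball and use (P1) and (P2). At all points $(x,z')$ with $0<z'\le r$, we get
$$U\simeq m,\qquad r|\nabla_xU|+r^2|\Delta_xU|\lesssim m.$$
Integrating $\partial_z(z^a\partial_zU)=-z^a\Delta_xU$ from $z=0$ gives $|\partial_zU|\lesssim zm/r^2$. Since $r+t\simeq r$, (4.5) follows again.

**Step 3. The test function.** Let $\chi\in C_c^\infty(B'(0,2))$ satisfy $0\le\chi\le1$ and $\chi=1$ on $B'(0,1)$. Let $\vartheta$ be smooth and nonincreasing, equal to 1 on $[0,1]$ and to 0 on $[2,\infty)$. Put
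$$\eta=\chi(y)\big(\vartheta(r)-\vartheta(r/\varepsilon)\big).$$
Then $0\le\eta\le1$ and $\iint|\nabla_{y,r}\eta|\,dy\,dr\le C$.

Let $V=\partial_{x_n}H=sJH/r$. We test the equation for $U$ with $\eta Ve^{-w}$. There is no boundary term at $z=0$. On the side $t>0$ we have $z^a\partial_zU\to0$. On the side $t<0$, $z^a\partial_zU$ is bounded and $V=O(z^{2s})$.

We have $\nabla U=e^w(\nabla H+H\nabla w)$ and $H\nabla(\eta V)-\eta V\nabla H=sH^2\nabla(\eta J/r)$. Hence
$$\int z^a\eta HV|\nabla w|^2\,dX=\int z^a\nabla H\cdot\nabla(\eta V)\,dX+s\int z^aH^2\,\nabla\Big(\frac{\eta J}{r}\Big)\cdot\nabla w\,dX.\tag{4.6}$$

Because $V=\partial_{x_n}H$, the first term on the right equals
$$\int z^a\Big(V\,\nabla H\cdot\nabla\eta-\tfrac12|\nabla H|^2\,\partial_{x_n}\eta\Big)dX .$$
Now $J\,dX=r\,dy\,dr\,d\theta$ and
$$z^a|\nabla H|^2\lesssim r^{-1}(\sin\theta)^{1-2s}(1+\cos\theta)^{2s-1}.$$
The angular factor is integrable on $(0,\pi)$. So this term is $O(1)$, uniformly in $\varepsilon$.

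Introduce the measure
$$d\mathfrak m=(\sin\theta)^{1-2s}(1+\cos\theta)^{2s}\,dy\,dr\,d\theta ,$$
so that $z^aH^2J\,dX=r^2d\mathfrak m$. Let $\mathcal Q=\int\eta\,r|\nabla w|^2d\mathfrak m$, which is finite by (4.5). Then (4.6) becomes
$$\mathcal Q=O(1)+\int\Big(r\nabla\eta+\eta\,r\frac{\nabla J}{J}-\eta\nabla r\Big)\cdot\nabla w\,d\mathfrak m.\tag{4.7}$$

**Step 4. The error terms.** By (4.5), (4.3) and the Cauchy–Schwarz inequality,
$$\int r|\nabla\eta||\nabla w|\,d\mathfrak m\le C,\qquad \int\eta E|\nabla w|\,d\mathfrak m\le C\sqrt{\mathcal Q}.\tag{4.8}$$
This controls the first two terms of the integral in (4.7). For the third, (4.4) gives, in the coordinates $(y,r,\theta)$,
$$\nabla r\cdot\nabla w=\partial_rw+\cos\theta\ \mathbf b\cdot\nabla_yw+O(E|\nabla w|).$$
For each fixed $\theta\in(0,\pi)$, two integrations by parts give
$$\iint\partial_r(r\eta\mathbf b)\cdot\nabla_yw\,dy\,dr=\iint\operatorname{div}_y(r\eta\mathbf b)\,\partial_rw\,dy\,dr .$$
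Expanding both sides and using (4.4), we obtain
$$\Big|\iint\eta\,\mathbf b\cdot\nabla_yw\,dy\,dr\Big|\lesssim\iint\big(r|\nabla\eta|+\eta E\big)|\nabla w|\,dy\,dr .$$
So the term containing $\mathbf b$ is also controlled by (4.8). The remaining term is
$$-\int\eta\,\partial_rw\,d\mathfrak m=\int w\,\partial_r\eta\,d\mathfrak m=c_s\int\chi(y)\log k(y,\varepsilon)\,dy+O(1),$$
with $c_s>0$, by (4.5). Altogether,
$$c_s\int\chi\log k(\cdot,\varepsilon)\,dy\ \ge\ \mathcal Q-C\sqrt{\mathcal Q}-C\ \ge\ -C'.$$
By (3.1), the positive part of $\log k(\cdot,\varepsilon)$ has bounded integral over $B'(0,2)$. Hence its negative part has bounded integral over $B'(0,1)$. ∎

## 5. Proof of Theorem A

It suffices to work in the epigraph $D$.

**The estimates.** By (3.1), (4.1) and Jensen's inequality, for $r\le\rho$,
$$\Big(\operatorname{avg}_{B'(y,\rho)}k(\cdot,r)^2\Big)^{1/2}\lesssim k(y,\rho)\lesssim\operatorname{avg}_{B'(y,\rho)}k(\cdot,r).\tag{5.1}$$
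On balls of radius less than $r$, the function $k(\cdot,r)$ is constant up to a bounded factor. So the weights $k(\cdot,r)$ satisfy a reverse Hölder inequality with exponent 2, uniformly in $r$. Gehring's lemma [Ge] gives $p_0>2$ such that
$$\operatorname{avg}_{B'(y_0,2R)}k(\cdot,r)^{p_0}\lesssim k(y_0,R)^{p_0}.$$
By the second inequality in (5.1), $\sup_{r\le\rho\le R}k(\cdot,\rho)$ is dominated on $B'(y_0,R)$ by the Hardy–Littlewood maximal function of $k(\cdot,r)1_{B'(y_0,2R)}$. The maximal theorem and monotone convergence as $r\to0$ give (1.1).

By (4.1), the functions $h_r=\log(k(\cdot,r)/k(y_0,R))$ are uniformly in BMO. By the John–Nirenberg inequality, they have bounded $L^2$ averages on $B'(y_0,2R)$. Also, (4.1) gives $|h_\rho(y)|\le C+\operatorname{avg}_{B'(y,\rho)}|h_r|$ for $r\le\rho\le R$. The same maximal function argument gives (1.2).

**The boundary values.** Let $\mu=\mu[u,e]$. By Lemma 3.1(a), for $r\le R$,
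$$\mu(B(\hat y,r))\lesssim\int_{B'(y,r)}\sup_{\rho\le R}k(\cdot,\rho)^2 .$$
The integrand is integrable by (1.1), so $\mu\ll\sigma$. Thus almost every $\xi$ has these three properties:

* $\partial D$ has a tangent plane at $\xi$, with inner normal $\nu$;
* $r^{1-n}\mu(\xi+r\,\cdot)$ converges weakly to $\frac{d\mu}{d\sigma}(\xi)\,\mathcal H^{n-1}|_{\nu^\perp}$;
* $k(\xi,r)$ stays between two positive constants as $r\to0$, by (1.2).

Fix such a point and let $u_r(x)=r^{-s}u(\xi+rx)$. By (P2) and (P3), these functions are locally bounded and equicontinuous. By (2.1), $\int_{|x|>T}u_r|x|^{-n-2s}dx\lesssim T^{-s}$ whenever $Tr$ is small.

So every sequence $r_j\to0$ has a subsequence along which $u_{r_j}$ converges locally uniformly and in $L^1_s$. By the Liouville theorem, the limit is $c(x\cdot\nu)^s_+$, and $c>0$.

Scaling gives $\mu[u_r,e]=r^{1-n}\mu(\xi+r\,\cdot)$. By Lemma 3.1(b) and (d), $\frac{d\mu}{d\sigma}(\xi)=\Gamma(1+s)^2(e\cdot\nu)c^2$. Hence $c$ does not depend on the subsequence, and $\partial_\nu^su(\xi)=c$. ∎

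The proof also shows that
$$d\mu[u,e]=\Gamma(1+s)^2\,(e\cdot\nu)\,(\partial_\nu^su)^2\,d\sigma.\tag{5.2}$$

## 6. Proof of Theorem B

### 6.1 Exterior corkscrews imply (1.2)

With exterior corkscrews, every boundary point is regular. So $u$ is admissible in small boundary balls.

An Ahlfors regular boundary with corkscrews on both sides is uniformly rectifiable [DJ]. We use the corona decomposition of David and Semmes in the form of [HMM, Lemma 2.2].

The boundary has a system of dyadic cubes $Q$, with centres $x_Q\in Q$ and sizes $\ell_Q$, such that $\operatorname{diam}Q\le C_1\ell_Q$ and $\sigma(Q)\simeq\ell_Q^{n-1}$. Given a small $\eta$ and a large $K_0$, these cubes split into bad cubes and trees, with the following properties.

* Each tree $\mathcal S$ has a top cube, and contains every cube between a member and the top.
* The bad cubes and tops inside any cube $Q_0$ have measures summing to at most $C\sigma(Q_0)$.
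* Each tree has a rotated $\eta$-Lipschitz graph such that, for all $Q\in\mathcal S$, the set $\Delta(x_Q,K_0\ell_Q)$ lies within $\eta\ell_Q$ of the graph.

Fix a small cube $Q_0$ and restrict the trees to its subcubes. Write $k(Q)=k(x_Q,\ell_Q)$. For a tree $\mathcal S$ with top $T$, put
$$F_{\mathcal S}(\zeta)=\sup_{\zeta\in Q\in\mathcal S}\big|\log(k(Q)/k(T))\big|.$$
We claim that
$$\int_TF_{\mathcal S}\,d\sigma\lesssim\sigma(T).\tag{6.1}$$

This implies (1.2). Treat each bad cube as a tree with one element, and note that $k(Q)$ is comparable to the value at the parent of $Q$. Then
$$\sup_{\zeta\in Q\subset Q_0}\big|\log(k(Q)/k(Q_0))\big|\le\sum_{\mathcal S}(C+F_{\mathcal S}(\zeta))\,1_{T(\mathcal S)}(\zeta).$$
Integrate, and use (6.1) and the packing condition.

To prove (6.1), normalize $\ell_T=k(T)=1$ and write the graph as $x_n=\phi(x')$. Let $B=B(x_T,C_2)$, with $C_2$ large in terms of $C_1$ and the constant $C_0$ for $M=1$. Take $K_0=10C_2$, and put
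$$d(y)=\inf_{Q\in\mathcal S}\big(|y-x_Q'|+\ell_Q\big).$$

Let $x\in\partial\Omega\cap4B$ and $Q\in\mathcal S$. Take the smallest $Q^*\in\mathcal S$ containing $Q$ with $x\in B(x_{Q^*},K_0\ell_{Q^*})$. Minimality gives $\ell_{Q^*}\le|x-x_Q|+\ell_Q$. So the height $v=|x_n-\phi(x')|$ satisfies
$$v\le2\eta\big(|x-x_Q|+\ell_Q\big)\le2\eta\big(2|x'-x_Q'|+v+2\ell_Q\big).$$
Hence $v\le8\eta\,d(x')$.

The two connected sets $4B\cap\{\pm(x_n-\phi)>8\eta d\}$ therefore miss $\partial\Omega$. For small $\eta$, the strip between them contains neither of the two corkscrew balls of $B(x_T,1)$. So one set lies in $\Omega$ and the other lies outside $\overline\Omega$. After a reflection,
$$D_{\rm in}\cap4B\subset\Omega\cap4B\subset D_{\rm out},$$
where $D_{\rm in}=\{x_n>\phi+8\eta d\}$ and $D_{\rm out}=\{x_n>\phi-8\eta d\}$.

Let $u_{\rm in}$ be harmonic in $D_{\rm in}\cap B$, zero in the rest of $B$, and equal to $u$ outside $B$. Define $u_{\rm out}$ likewise. These functions are admissible in $B$ for their epigraphs, and $u_{\rm in}\le u\le u_{\rm out}$ by comparison.

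Both satisfy $m(x_T,1)\simeq1$. For the lower bound, both equal $u\simeq1$ near $x_T+2C_2e_n$. For the upper bound, both are dominated by the Poisson integral of $u$ in $B$.

For $Q\in\mathcal S$, the point $x_Q+\ell_Qe_n$ lies in all three domains, at distance comparable to $\ell_Q$ from each boundary. By (2.1),
$$k_{\rm in}(y,\ell_Q)\lesssim k(Q)\lesssim k_{\rm out}(y,\ell_Q)\qquad\text{for }y\in B'_Q:=B'(x_Q',\ell_Q).$$
Thus $|\log k(Q)|\le\Psi$ on $B'_Q$, where
$$\Psi=C+\sup_{r\le1}|\log k_{\rm in}(\cdot,r)|+\sup_{r\le1}|\log k_{\rm out}(\cdot,r)|.$$
By Theorem A for epigraphs, $\Psi$ has bounded integral over $B'(x_T',C_1+1)$. We restrict $\Psi$ to this ball.

The set $\{F_{\mathcal S}>\tau\}$ is a union of cubes $Q\in\mathcal S$ with $B'_Q\subset\{\Psi>\tau\}$. Choose a disjoint Vitali subfamily of the balls $B_Q'$. Each $x_Q$ is within $\eta\ell_Q$ of the graph, so the corresponding balls $B(x_Q,C\ell_Q)$ cover $\{F_{\mathcal S}>\tau\}$. Hence $\sigma\{F_{\mathcal S}>\tau\}\lesssim|\{\Psi>\tau\}|$. Integrating in $\tau$ proves (6.1).

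### 6.2 Existence of the derivative

By the packing condition, for almost every $\zeta$ all small cubes containing $\zeta$ belong to one tree. Then $d(\zeta')=0$, and $\zeta$ lies on the graph of that tree.

At almost every such point, $\phi$ and $d$ are differentiable and $\nabla d(\zeta')=0$. By Theorem A, we may also assume that $u_{\rm in}$ and $u_{\rm out}$ have fractional normal derivatives $0<c_{\rm in}\le c_{\rm out}<\infty$ at $\zeta$. They have the same normal $\nu$.

The blow-ups of $u$ at $\zeta$ lie between those of $u_{\rm in}$ and $u_{\rm out}$. By (P2) and the Liouville theorem, they are precompact and every limit has the form $c(x\cdot\nu)_+^s$. Put
$$\Lambda=\lim_{\rho\to0}\ \inf_{D_{\rm in}\cap B(\zeta,\rho)}\frac{u}{u_{\rm in}}\in[1,\infty).$$
Clearly $c\ge\Lambda c_{\rm in}$. It remains to prove equality.

Suppose that $c>\Lambda c_{\rm in}$ along a sequence $r_j\to0$. Then, for some $c_0>0$ and all large $j$,
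$$u-\Lambda u_{\rm in}\ge2c_0r_j^s\quad\text{on }W_j=B(\zeta+3r_j\nu,r_j/2).$$
Given $\tau\in(0,1)$, the function $v=u-(\Lambda-\tau)u_{\rm in}$ is nonnegative in a fixed ball about $\zeta$. So, for large $j$,
$$L\big(v_+-c_0r_j^s1_{W_j}\big)\ge-C_\tau+c'r_j^{-s}>0\quad\text{in }D_{\rm in}\cap B(\zeta,2r_j).$$
Therefore $v$ dominates, in this set, the harmonic function with exterior data $c_0r_j^s1_{W_j}$. By (P3), $v\ge c_1u_{\rm in}$ in $B(\zeta,r_j)$, with $c_1>0$ independent of $\tau$. Hence $\Lambda\ge\Lambda-\tau+c_1$, which is false for $\tau<c_1$.

### 6.3 Estimate (1.2) implies exterior corkscrews

Fix $\Delta=\Delta(\xi,R)$ with $R$ small, and normalize $k(\xi,R)=1$. By (1.2), there is $F\subset\Delta$ with $\sigma(F)\ge\sigma(\Delta)/2$ such that $k(\zeta,r)\simeq1$ for all $\zeta\in F$ and $r\le R$.

Let $\rho>0$ be small. We claim that there are $\zeta\in F$ and $r\in(c(\rho)R,R)$ such that $\Delta(\zeta,2r)$ lies within $\rho r$ of $F$.

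Suppose this fails at a scale $r$ for every $\zeta\in F$. Taking a maximal $6r$-separated subset of $F$ and using Ahlfors regularity gives
$$\sigma\{x:\rho r/2<\operatorname{dist}(x,F)<3r\}\gtrsim\rho^{n-1}\sigma(F).$$
For $r=(\rho/6)^jR$, these are disjoint subsets of $\Delta(\xi,4R)$. So at most $C\rho^{1-n}$ of these scales can fail. This proves the claim.

Replace $u$ by $r^{-s}u(\zeta+r\,\cdot)$ and rescale the sets accordingly. Suppose that every point of $B_1\setminus\Omega$ is within $\rho$ of $\partial\Omega$. Then $B_1\setminus\Omega$ is covered by $C\rho^{1-n}$ balls of radius $3\rho$ centred on $F$. By (2.1),
$$\omega(B_1)\lesssim\rho^{1-n}\rho^{n-s}=\rho^{1-s}.$$

In $B_1$ we have $u=h-G_{B_1}\omega$, where $h$ is the Poisson integral of $u$. By (2.1), $u\simeq1$ on an interior corkscrew ball outside $B_1$ at bounded distance. Hence $h\gtrsim1$ on $B_{1/2}$. On the other hand, $u\lesssim t^s$ on $B_t$, and $\|G_{B_1}\omega\|_{L^1}\lesssim\omega(B_1)$. Integrating over $B_t$ gives
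$$t^n\le Ct^{n+s}+C\rho^{1-s}\qquad(0<t<1/2).$$
This is false if we choose first $t$ and then $\rho$ small.

Scaling back, $B(\xi,3R)$ contains an exterior ball of radius $\rho\,c(\rho)R$. This proves Theorem B. ∎

## 7. The shift theorems

Now $\Omega$ is a bounded Lipschitz domain, and constants may depend on it.

### 7.1 Function spaces and the Green function

Let $Q,P$ denote Whitney cubes of $\Omega$, with centres $x_Q$ and side lengths $\ell_Q$. Let $\{\psi_Q\}$ be an associated smooth partition of unity. For $|\alpha|\le2$, define $X^{\alpha,p}\subset\mathcal D'(\Omega)$ by
$$[v]_{Q,\alpha}=\|(\psi_Qv)(x_Q+\ell_Q\,\cdot)\|_{H^{\alpha,p}(\mathbb R^n)},\qquad
\|v\|_{X^{\alpha,p}}^p=\sum_Q\ell_Q^{\,n-\alpha p}[v]_{Q,\alpha}^p .$$
The space $C_c^\infty(\Omega)$ is dense in $X^{\alpha,p}$, and
$$X^{\alpha,p}=\widetilde H^{\alpha,p}(\Omega)\quad(\alpha>\tfrac1p-1),\qquad X^{\alpha,p}=H^{\alpha,p}(\Omega)\quad(\alpha<\tfrac1p).\tag{7.1}$$
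This is the refined localization property; see [Tr, Lo]. It is immediate for $\alpha=0$ and is Hardy's inequality for $\alpha=2$. The other cases follow by complex interpolation, duality, and the identity $\widetilde H^{\alpha,p}(\Omega)=H^{\alpha,p}(\Omega)$ for $1/p-1<\alpha<1/p$.

Fix $x_0\in\Omega$. Put $g=\min\{G(\cdot,x_0),1\}$ and $g_Q=g(x_Q)$. Jakubowski's theorem [Ja] states that
$$G(x,y)\simeq\frac{g(x)g(y)}{g(A)^2}\,|x-y|^{2s-n}.\tag{7.2}$$
Here $A\in\Omega$ is any point with $\delta(A)\simeq R$ and $|A-x|\lesssim R$, where $R=\delta(x)+\delta(y)+|x-y|$.

Let $R_{QP}$ be the least dyadic number that is at least $\ell_Q+\ell_P+|x_Q-x_P|$. For each dyadic $R$, choose boundary-centred balls $\mathcal B$ of radius $CR$ with bounded overlap, such that every pair $Q,P$ with $R_{QP}=R$ lies in one of them. Let $g_{\mathcal B}$ be the value of $g$ at an interior corkscrew point of $\mathcal B$. For such a pair, set
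$$\Theta_{QP}=\frac{g_Qg_P}{g_{\mathcal B}^2}R^{2s-n},\qquad (Ta)_Q=\sum_P\Theta_{QP}\,\ell_P^{\,n-2s}a_P .$$

**Lemma 7.1.** *For $f\in C_c^\infty(\Omega)$ there is a decomposition $Gf=v+w$, linear in $f$, such that*
$$[v]_{Q,\alpha}\lesssim\sum_{P\text{ touching }Q}\ell_P^{2s}[f]_{P,\alpha-2s},\qquad [w]_{Q,2}\lesssim(Ta)_Q,$$
*where $a_P=\ell_P^{2s}[f]_{P,-2}$.*

*Proof.* Let $f_P=\psi_Pf$. Let $\tilde\psi_P$ be a slightly larger cutoff, equal to 1 within $c\ell_P$ of $\operatorname{supp}\psi_P$. Put
$$v_P=\tilde\psi_P\,\mathcal If_P,\qquad h_P=f_P-Lv_P=L\big((1-\tilde\psi_P)\mathcal If_P\big).$$
Then $Gf_P=v_P+Gh_P$. Set $v=\sum v_P$ and $w=\sum Gh_P$. The bound for $v$ holds because $\mathcal I$ locally gains $2s$ derivatives.

Use the second formula for $h_P$ near $P$ and the first far from $P$. This gives
$$|\nabla^jh_P(y)|\lesssim a_P\,\ell_P^n(\ell_P+|y-x_P|)^{-n-2s-j}.\tag{7.3}$$
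Hence $|Gh_P|\lesssim a_P\ell_P^{n-2s}G_P$, where $G_P(x)=m_{G(x,\cdot)}(x_P,\ell_P)$.

The function $G_P$ is nonnegative and superharmonic in $\Omega$, and $G_P\gtrsim\ell_P^{2s-n}$ on $P$. Let $x\in\operatorname{supp}\psi_Q$ and $\rho=\delta(x)/4$. By (P1) and (7.2),
$$\rho^{2s}\ell_P^{2s}R_{QP}^{-n-2s}\lesssim m_{G_P}(x,\rho)\lesssim G_P(x)\lesssim\min\{G(x,x_P),\ell_P^{2s-n}\}\lesssim\Theta_{QP}.$$
Also, $\ell_P+|y-x_P|\simeq R_{QP}$ for $y\in B(x,2\rho)$. So (P2) and (7.3) give
$$\rho^j|\nabla^jGh_P(x)|\lesssim\Theta_{QP}\,\ell_P^{n-2s}a_P\qquad(j\le2).$$
Summing over $P$ finishes the proof. ∎

### 7.2 Sufficiency in Theorem C

For dyadic $r$, put $\|a\|_{r,p}=\big(\sum_{\ell_Q=r}r^{n-1}|a_Q|^p\big)^{1/p}$. Define
$$\beta=\max\Big\{\beta_0,\ s-\frac{n-1}{p_0}\Big\},\qquad \gamma(p)=s-(s-\beta)\Big(1-\frac{p_0}{p}\Big)_+ .$$
For $r\le R$, we claim that
$$\|g1_{\mathcal B}\|_{r,p}\lesssim R^{(n-1)/p}(r/R)^{\gamma(p)}g_{\mathcal B}.\tag{7.4}$$

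For $p\le p_0$ and small $R$, this follows from (1.1) and (2.1). Larger $R$ are handled by a finite covering. The case $p=p_0$, together with (P3), gives $g_Q\lesssim(r/R)^\beta g_{\mathcal B}$ for each single cube. Interpolating between these two bounds gives (7.4) for $p>p_0$.

**Proposition 7.2.** *The map $L:\widetilde H^{\alpha,p}(\Omega)\to H^{\alpha-2s,p}(\Omega)$ is an isomorphism whenever*
$$2s-1-\gamma(p')<\alpha-\frac1p<\gamma(p).$$

*Proof.* Let $T_{\rho,R}$ be the part of $T$ with $\ell_P=\rho$ and $R_{QP}=R$. By Hölder's inequality and (7.4) with exponent $p'$,
$$(T_{\rho,R}a)_Q\lesssim\Big(\frac\rho R\Big)^{\gamma(p')+1-2s}R^{-(n-1)/p}\sum_{\mathcal B\supset Q}\frac{g_Q}{g_{\mathcal B}}\,\|a1_{\mathcal B}\|_{\rho,p}.\tag{7.5}$$
Put $\theta=\alpha-1/p$. Applying (7.4) with exponent $p$, and using bounded overlap, gives
$$r^{-\theta}\|T_{\rho,R}a\|_{r,p}\lesssim\Big(\frac rR\Big)^{\gamma(p)-\theta}\Big(\frac\rho R\Big)^{\gamma(p')+1-2s+\theta}\rho^{-\theta}\|a\|_{\rho,p}.\tag{7.6}$$
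Both exponents are positive. So the sum of the coefficients over $R\ge\max\{r,\rho\}$ is at most $C\min\{r/\rho,\rho/r\}^c$ for some $c>0$. By Young's inequality, $T$ is bounded for the norm $\big(\sum_r r^{-\theta p}\|a\|_{r,p}^p\big)^{1/p}$.

By Lemma 7.1, $G$ therefore extends to a bounded map $X^{\alpha-2s,p}\to X^{\alpha,p}$. Since $s-1<\theta<s$, (7.1) identifies these spaces with $H^{\alpha-2s,p}(\Omega)$ and $\widetilde H^{\alpha,p}(\Omega)$. The map $L$ is bounded in the other direction, and $LG=\mathrm{Id}$ by density.

Finally, let $\varphi\in C_c^\infty(\Omega)$ and $f=L\varphi|_\Omega$. The truncations $\sum_{\ell_Q>\varepsilon}\psi_Qf$ converge to $f$ both in $X^{\alpha-2s,p}$ and boundedly pointwise. Hence the extended operator satisfies $GL\varphi=\varphi$. By density, $GL=\mathrm{Id}$. ∎

We have $\gamma(p)=s$ for $p\le2$. Since $s-\beta<\kappa/2$, we also have
$$\gamma(p)>s-\kappa\Big(\frac12-\frac1p\Big)\qquad(p>2).$$
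So Proposition 7.2 covers the whole region (1.3). By real interpolation, it also holds for the Besov spaces $B^\alpha_{p,q}$ with $1\le q\le\infty$.

### 7.3 Proof of Theorem D

Let $p\le p_0$, so that $\gamma(p)=s$. Put $\alpha_0=s+1/p-\varepsilon$ and $\alpha_1=s+1/p+\varepsilon$, with $0<\varepsilon<\min\{s,1-s\}$. By (7.1),
$$Y:=B^{1/p-s}_{p,1}(\Omega)=(X^{\alpha_0-2s,p},X^{\alpha_1-2s,p})_{1/2,1},$$
and $C_c^\infty(\Omega)$ is dense in $Y$.

Take $f\in C_c^\infty(\Omega)$, and put $\bar a_P=\ell_P^{2s}[f]_{P,\alpha_0-2s}\gtrsim a_P$. Real interpolation of weighted sequence spaces gives
$$\sum_\rho\rho^{-s}\|\bar a\|_{\rho,p}\lesssim\|f\|_Y.\tag{7.7}$$

**The Besov estimate.** Write $u=v+w$ as in Lemma 7.1. The map $f\mapsto v$ is bounded from $X^{\alpha_i-2s,p}$ to $X^{\alpha_i,p}$ for $i=0,1$. Hence $\|v\|_{B^{s+1/p}_{p,1}}\lesssim\|f\|_Y$.

In (7.6) with $\theta=s$, the first exponent is zero and the second is positive. With (7.7), this gives $\sup_rr^{-s}\|T\bar a\|_{r,p}\lesssim\|f\|_Y$. So the pieces $w_r=\sum_{\ell_Q=r}\psi_Qw$ satisfy
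$$\|w_r\|_{X^{\alpha_0,p}}\lesssim r^\varepsilon\|f\|_Y,\qquad\|w_r\|_{X^{\alpha_1,p}}\lesssim r^{-\varepsilon}\|f\|_Y.$$
Therefore $w=\sum_r w_r$ has norm at most $C\|f\|_Y$ in $(X^{\alpha_0,p},X^{\alpha_1,p})_{1/2,\infty}\subset B^{s+1/p}_{p,\infty}(\mathbb R^n)$.

**The trace.** For a fixed large aperture $A$, put
$$\mathcal Na(\xi)=\sup\{\ell_Q^{-s}a_Q:\ |x_Q-\xi|\le A\ell_Q\}.$$
By (7.5) and (1.1),
$$\|\mathcal N T_{\rho,R}\bar a\|_{L^p(\partial\Omega)}\lesssim(\rho/R)^{\gamma(p')+1-s}\rho^{-s}\|\bar a\|_{\rho,p}.$$
Summing over $R\ge\rho$ and using (7.7) gives $\|\mathcal NT\bar a\|_{L^p}\lesssim\|f\|_Y$.

Since $\alpha_0>0$, Lemma 7.1 gives $\operatorname{avg}_Q|u|\lesssim(T\bar a)_Q$. So we have a nontangential maximal inequality for the Whitney averages of $|u|/\delta^s$.

For $f\in C_c^\infty(\Omega)$, the limits exist almost everywhere by Theorem A, because $f$ is a difference of two nonnegative test functions. Density and the maximal inequality give the limits, and (1.4), for all $f\in Y$.

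**The Pohozaev identity.** Let $0\le f\in C_c^\infty(\Omega)$. We claim that, for all $\zeta\in C_c^\infty(\mathbb R^n)$ and $e\in\mathbb R^n$,
$$\langle[L,\zeta]u,\partial_eu\rangle=\Gamma(1+s)^2\int_{\partial\Omega}\zeta\,(e\cdot\nu)(\partial_\nu^su)^2d\sigma-\int f\,(2\zeta\,\partial_eu+u\,\partial_e\zeta).$$
By a partition of unity, there are three cases.

* If $\zeta$ is supported outside $\overline\Omega$, both sides vanish.
* If $\zeta$ is supported in $\Omega$, the left side is $\int\zeta(u\,\partial_ef-f\,\partial_eu)$. Integrate by parts.
* If $\zeta$ is supported in a small boundary ball, use Lemma 3.1(c) and (5.2). These give the claim for an open cone of vectors $e$, and hence for all $e$ by linearity.

Take $e=e_j$ and $\zeta=\zeta_j$, where $\zeta_j=x_j$ near $\overline\Omega$, and sum over $j$. By Plancherel's theorem and mollification,
$$\sum_j\langle[L,\zeta_j]u,\partial_ju\rangle=-2s\,\mathcal E(u,u)=-2s\langle f,u\rangle.$$
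This gives (1.5). By polarization, it holds for all $f\in C_c^\infty(\Omega)$.

Extension by zero is bounded on $B^{1/2-s}_{2,1}(\Omega)$, and (1.4) controls $x\cdot\nabla u$ in the dual space $B^{s-1/2}_{2,\infty}$. So every term of (1.5) is continuous in $f\in B^{1/2-s}_{2,1}(\Omega)$. Density finishes the proof. ∎

## 8. Necessity in Theorem C

Suppose (1.3) fails. Taking adjoints replaces $(\alpha,p)$ by $(2s-\alpha,p')$ and preserves (1.3). So we may assume that $\alpha$ lies above the nonempty interval that (1.3) allows for this $p$. That is,
$$\alpha\ge s+\frac1p\qquad\text{or}\qquad\alpha>s-\frac\kappa2+\frac{1+\kappa}p.\tag{8.1}$$

Suppose $L$ is an isomorphism on $\Omega$ for these exponents. Take a nonzero $0\le f\in C_c^\infty(\Omega)$. By uniqueness in the range (1.3), the solution in $\widetilde H^{\alpha,p}(\Omega)$ is $u=Gf$. By (7.1),
$$\int_\Omega u^p\delta^{-\alpha'p}<\infty\qquad\text{for }0\le\alpha'\le\min\{\alpha,2\}.\tag{8.2}$$

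By (5.1), $\int_{\{\delta\simeq r\}}u^p\gtrsim r^{1+sp}$ for all small $r$. So the first case of (8.1) contradicts (8.2) on every Lipschitz domain.

For the second case we use Cantor sets and sectors, as in [MY], with explicit barriers. Let $S\subset\mathbb R^{n-1}$ be a closed unbounded Cantor set containing 0 that is Ahlfors regular of dimension $n-1-\kappa$. If this dimension is zero, take $S=\{0\}$. Put
$$D=\{x_n>-M\operatorname{dist}(x',S)\},\qquad \vartheta=s-\frac\kappa2+\varepsilon ,$$
where $\varepsilon>0$ is small.

**Lemma 8.1.** *If $M$ is large, then for each $\xi\in S\times\{0\}$ there is a continuous $h\ge0$, subharmonic in $D$ and zero outside $D$, with*
$$h(x)\lesssim|x-\xi|^\vartheta,\qquad h(\xi+re_n)\simeq r^\vartheta .$$
*The constants do not depend on $\xi$.*

*Proof.* Translate $\xi$ to the origin.

*Case $\kappa=2s$.* Here $\vartheta=\varepsilon$. The set $Z=S\times\mathbb R$ carries a product measure $\varpi$ that is Ahlfors regular of dimension $n-2s$. For $j\in\mathbb Z$, put
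$$A_j=\{2^{j-1}\le|x|\le2^{j+2},\ x_n\le0\},\qquad U_j=\mathcal I(\varpi|_{A_j}).$$
If $x\notin D$ and $2^j\le|x|\le2^{j+1}$, then $x_n\le0$ and $\operatorname{dist}(x,Z)\le|x|/M$. Hence
$$U_j(x)\gtrsim\int_{2^{j+2}/M}^{2^{j-2}}\frac{d\rho}\rho\gtrsim\log M.$$

Let $\chi\ge0$ be a test function that equals 1 near $A_0$ and vanishes on the ray $\{re_n:r\ge0\}$. Put $\chi_j=\chi(2^{-j}\cdot)$. The argument for (7.3) gives
$$L(\chi_jU_j)=\varpi|_{A_j}-L((1-\chi_j)U_j)\ge-C\,2^{jn}(2^j+|x|)^{-n-2s}.$$
Also, $L|x|^\varepsilon=-c_\varepsilon|x|^{\varepsilon-2s}$ with $c_\varepsilon>0$. Define
$$h_0=|x|^\varepsilon-\frac{C_*}{\log M}\sum_j2^{j\varepsilon}\chi_jU_j .$$
For a suitable $C_*$ independent of $M$, we have $h_0\le0$ outside $D$. In $D$,
$$Lh_0\le\Big(-c_\varepsilon+\frac{C}{\log M}\Big)|x|^{\varepsilon-2s}\le0$$
when $M$ is large. Take $h=(h_0)_+$. It is continuous because $h_0$ is smooth in $D$ and upper semicontinuous.

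*Case $n=2$, $s>1/2$.* Here $\kappa=1$ and $S=\{0\}$. With $b=\frac12-s+\varepsilon$, put
$$h_0(x)=\int_0^\infty\big(t^{2s-2}-|x+te_2|^{2s-2}\big)t^b\,dt .$$
This function is continuous, homogeneous of degree $\vartheta$, and positive at $e_2$. It is harmonic off the closed negative $x_2$-axis.

For $\varepsilon=0$, in terms of the analytically continued Beta function,
$$-h_0(-e_2)=\mathrm B(\tfrac32-s,2s-1)+\mathrm B(\tfrac12-s,2s-1)=0 .$$
At $x=-e_2$, the integrand is positive for $t<1/2$ and negative for $t>1/2$. So $2^bh_0(-e_2)$ is strictly decreasing in $b$. Thus $h_0(-e_2)<0$ for $\varepsilon>0$, and $h_0\le0$ outside $D$ when $M$ is large. Again take $h=(h_0)_+$. ∎

Let $\Omega=D\cap\{|x'|<10,\ x_n<10\}$, and choose $f$ supported outside $B(0,5)$. Fix $\xi\in S\times\{0\}$ with $|\xi|\le1$. The barrier $h$ lies below its harmonic replacement in $D\cap B(\xi,2)$. By (P3), that replacement is at most $Cu$ in $B(\xi,1)$. Hence $u(\xi+re_n)\gtrsim r^\vartheta$ for $r<1$.

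We can choose at least $c\,r^{-(n-1-\kappa)}$ such points $\xi$ that are $r$-separated. By Harnack's inequality,
$$\int_{\{\delta\simeq r\}}u^p\gtrsim r^{1+\kappa+\vartheta p}.$$
So (8.2) fails for $\alpha'=\vartheta+(1+\kappa)/p$.

The first case of (8.1) is already excluded, so $\alpha<2$. In the second case, we can choose $\varepsilon$ so small that $\alpha'\le\alpha$. This contradiction completes the proof of Theorem C. ∎
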